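\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remarks}{Remarks}

\def\ee{\varepsilon}
\def\esp{{\mathbb E}}
\def\pb{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Un{{\bf 1}}
\def\EE{{\cal E}}
\def\FF{{\cal F}}
\def\OO{{\cal O}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
\LARGE\bf Confined fractional Brownian motion:\\ Yaglom limit and exact asymptotics
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $\tau$ be the exit time from a symmetric convex body of an $n$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$, started at an interior point. We prove that
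$$\pb[\tau>T]\;\sim\; c\,T^{-\theta}e^{-\kappa T},\qquad \theta=\frac{n(2H-1)^2}{8},$$
and that, given $\{\tau>T\}$, both ends of the path converge in law. Thus fractional Brownian motion has a Yaglom limit and can be conditioned never to exit. The same holds for every even convex confining potential and, with $\theta=0$, for Gaussian Riemann-Liouville processes of any parameter $H>0$. We deduce the exact, non-logarithmic, small deviation asymptotics of these processes in all $L_p$-norms, $1\le p\le\infty$.
\end{abstract}

\def\abstractname{R\'esum\'e}
\begin{abstract}
\noindent
Nous donnons un \'equivalent de la probabilit\'e qu'un mouvement brownien fractionnaire reste longtemps dans un corps convexe sym\'etrique, et nous \'etablissons l'existence de la limite de Yaglom et du processus conditionn\'e \`a ne jamais sortir. Il en r\'esulte l'asymptotique exacte des petites d\'eviations dans toutes les normes $L_p$.
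\end{abstract}

\section{Introduction}

Consider a continuous process in $\R^n$ and its exit time $\tau$ from a bounded set. The confinement problem asks for an equivalent of $\pb[\tau>T]$ as $T\to\infty$, and for a description of the surviving paths. For Brownian motion, the first Dirichlet eigenfunction gives the answer. The probability is equivalent to $ce^{-\kappa T}$, the conditional law of the position at time $T$ converges (this is the {\em Yaglom limit}), and so does the conditional law of any initial piece of the path. The Markovian theory is presented in \cite{CMS}.

For fractional Brownian motion with $H\neq1/2$ this spectral approach is not available. Li and Linde \cite{LL} and Shao \cite{Sh} proved that
$$\log\pb[\tau>T]\;\sim\;-\kappa T$$
for a symmetric interval. By self-similarity this is a statement on small deviations in the supremum norm, and Lifshits and Simon \cite{LS} extended it to a large class of semi-norms and of stable processes. Later work, including the recent papers \cite{Zh} \cite{TWY}, stays at the logarithmic level. The exception is the $L_2$-norm, where Chigansky and Kleptsyna \cite{CK} obtained the exact asymptotics from the eigenvalues of the covariance. To our knowledge, neither the order of $e^{\kappa T}\pb[\tau>T]$ nor the existence of the conditional limits was known for any $H\ne1/2$.

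We solve the confinement problem for all $H\in(0,1)$ and all symmetric convex bodies, hence for every bounded interval when $n=1$. More generally, let $V$ be an even convex confining potential, possibly taking the value $+\infty$. Our main result, Theorem \ref{tB}, states that fractional Brownian motion $B$ satisfies
\begin{equation}\label{main}
\esp\exp\Big(-\int_0^TV(x+B_t)\,dt\Big)\;\sim\;c(x)\,T^{-\theta}e^{-\kappa T},
\qquad \theta=\frac n2\Big(H-\frac12\Big)^2 .
\end{equation}
It also states that, under the corresponding weighted probability, the two ends of the path converge in law to independent limits. The exponent $\theta$ does not depend on $V$. For $n=1$ we get in particular
$$\pb\Big[\sup_{0\le t\le1}|B_t|\le\ee\Big]\;\sim\;c\,\ee^{(2H-1)^2/(8H)}\exp\big(-\kappa\,\ee^{-1/H}\big),\qquad\ee\downarrow0 .$$

Our starting point is the key idea of \cite{LS}, which for the supremum norm goes back to \cite{LL}. After any time, a Riemann-Liouville process is a fresh copy of itself plus an extrapolation of its past, and Anderson's inequality allows one to discard the extrapolation. This makes the survival probability submultiplicative. We show that only a bounded factor is lost in this step. Indeed, the same inequality forces the past of a surviving path to be small, and the extrapolation of a small past can be cancelled at a bounded Cameron-Martin cost. This leads to a Perron-Frobenius theorem for the Markov process of extrapolations. The past of fractional Brownian motion before time $0$ is not confined. Cancelling its effect has a cost at every scale up to $T$, which produces the factor $T^{-\theta}$.

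Some other ingredients are borrowed too. Markovian lifts of fractional processes are used in \cite{Ha} \cite{VZ}. The principle that a bounded interaction between past and future yields a Perron-Frobenius theorem is Ruelle's \cite{Ru}. Our way of combining equicontinuity with an accessible point is in the spirit of \cite{LaS}. That the long memory part of $B$ is a Cameron-Martin shift away from the origin was exploited in \cite{CLRS}.

Sections 3 and 4 treat Riemann-Liouville processes, and Section 5 treats fractional Brownian motion. Section 6 contains the applications and compares them with the known cases.

\section{Preliminaries}

\subsection{Potentials and Gaussian inequalities}

\begin{definition}
A {\em potential} is an even, convex, lower semi-continuous function $V:\R^n\to[0,+\infty]$ which vanishes at $0$, is finite near $0$ and tends to $+\infty$ at infinity. We write $\OO$ for the interior of $\{V<\infty\}$.
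\end{definition}

We fix a potential $V$. It is continuous on $\OO$, infinite outside $\overline\OO$, and satisfies $V(x)\ge c_0|x|-C_0$ for some $c_0,C_0>0$. For a continuous path $y$, set
$$w_T(y)=\exp\Big(-\int_0^TV(y(t))\,dt\Big).$$
Call a function {\em bell-shaped} if it is non-negative, bounded, even, log-concave and upper semi-continuous. Examples are $w_T$ and the indicators of closed symmetric convex sets.

Let $X$ be a centered Gaussian vector in a separable Fr\'echet space, let $\varphi,\psi$ be bell-shaped, and let $W$ be a Brownian motion in $\R^n$ with filtration $(\FF_t)$. We use the following facts; see \cite{Ro} for (B) and \cite{Bo} for the others.

\medskip
(A) $\esp\varphi(X+h)\le\esp\varphi(X)$ for every $h$. (Anderson)

\medskip
(B) $\esp[\varphi(X)\psi(X)]\ge\esp\varphi(X)\,\esp\psi(X)$. (Royen)

\medskip
(C) If $f(y,h)$ is bounded, measurable and jointly log-concave, then $\esp f(X,h)$ is log-concave in $h$. (Pr\'ekopa, Borell)

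\medskip
(D) For $g\in L_2[0,T]$ put $\EE_T(g)=\exp(\int_0^Tg\cdot dW-\frac12\int_0^T|g|^2)$. For a bounded functional $\Psi$ on $C[0,T]$,
$$\esp\,\Psi\Big(W+\int_0^\cdot g\Big)=\esp[\EE_T(g)\Psi(W)].\qquad\mbox{(Cameron-Martin)}$$
If $\Psi$ is even and non-negative, symmetry shows that this is at least $e^{-\|g\|_2^2/2}\,\esp\Psi(W)$.

\medskip
Paths take their values in $\R^n$. The letters $c,C$ denote positive finite constants which may vary between occurrences. They never depend on $T$, nor on the parameter $L$ of Section 5.

\subsection{Riemann-Liouville processes and fractional Brownian motion}

Fix $H>0$ and put $s=H+1/2$. For $a\in\R$, let $I^a$ be the convolution with the distribution $t_+^{a-1}/\Gamma(a)$. It acts on distributions vanishing near $-\infty$, and $I^aI^{a'}=I^{a+a'}$, $I^0={\rm Id}$ (see \cite{SKM}). We write $D^s=I^{-s}$. Functions on $\R_+$ are extended by zero, and $S_ty$ denotes the restriction of $y(t+\cdot)$ to $\R_+$.

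The {\em Riemann-Liouville process} (RLP) is the continuous process
$$R_t=I^s(dW)(t)=\frac1{\Gamma(s)}\int_0^t(t-v)^{s-1}\,dW_v .$$
Its {\em extrapolation} at time $t$ is $\Pi_t=S_tI^s(\Un_{[0,t]}dW)$. The property called extrapolation-homogeneity in \cite{LS} reads
\begin{equation}\label{ext}
S_tR=\Pi_t+R^{(t)},
\end{equation}
where $\Pi_t$ is $\FF_t$-measurable and $R^{(t)}$, the RLP built on $W_{t+\cdot}-W_t$, is independent of $\FF_t$.

When $H<1$, let $\tilde W$ be an independent copy of $W$ and define the {\em long memory process} (LMP)
$$M_t=\frac1{\Gamma(s)}\int_0^\infty\big((t+y)^{s-1}-y^{s-1}\big)\,d\tilde W_y .$$
Then $B=R+M$ is a fractional Brownian motion with independent coordinates. Any other normalization of $B$ can be absorbed into $V$.

\subsection{The space of extrapolations}

\begin{definition}
Let $E$ be the space of functions on $\R_+$ of the form $h=b+I^sg$, where $b$ is continuous and vanishes on $[1,\infty)$, and $g\in L_2(\R_+)$. Its norm $\|h\|$ is the infimum of $\|b\|_\infty+\|g\|_2$ over such decompositions. We set $E_0=\{h\in E:\,h(0)\in\OO\}$.
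\end{definition}

Since $s>1/2$, $I^s$ maps $L_2(\R_+)$ continuously into $C(\R_+)$. Hence $E$ is a separable Banach space continuously embedded in $C(\R_+)$, its Borel sets are generated by the evaluations, and $E_0$ is open. The letters $b,g$ always denote functions as in this definition.

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. The function $D^s(1-\chi)=-I^{1-s}\chi'$ is smooth and $O(t^{-s})$, so $E$ contains the constants. In the same way, $C_c^\infty(0,1)\subset I^s(L_2)$.

Let ${\cal Y}$ be the set of continuous functions $y$ on $\R$ which vanish near $-\infty$, are smooth on $(1/4,\infty)$, and satisfy $D^sy=0$ there. With $k=\lfloor s\rfloor+2$, put
$$N(y)=\int_{-\infty}^0\frac{|y(v)|\,dv}{(1+|v|)^{1+H/2}}+\|y\|_{C^k[1/2,2]} .$$

\begin{lemma}\label{compact}
If $y\in{\cal Y}$, then $S_0y\in E$. If a subset of ${\cal Y}$ is bounded for $N$, and its restrictions to $[0,1]$ are relatively compact in $C[0,1]$, then its image under $S_0$ is relatively compact in $E$.
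\end{lemma}

\pf The function $z=(1-\chi)y$ is smooth and vanishes on $(-\infty,1/2]$, and so does $g=D^sz$. On $\R_+$ we have $y=b+I^sg$ with $b=\chi y$. Since $g=I^{k-1-s}z^{(k-1)}$, both $g$ and $g'$ are bounded on $[0,2]$ by $CN(y)$. For $t\ge2$, the equation $D^sy=0$ gives
$$g(t)=-D^s(\chi y)(t)=-\frac1{\Gamma(-s)}\int_{-\infty}^1(t-v)^{-1-s}\chi(v)y(v)\,dv,$$
which is zero if $s$ is an integer. Here $t-v\ge\frac12\max(t,1+|v|)$, so
$$|g(t)|+|g'(t)|\le C\,t^{-(1+H)/2}\Big(N(y)+\sup_{[0,1]}|y|\Big).$$
Thus $g\in L_2$. Over a subset as in the statement, the functions $g$ are uniformly Lipschitz and have a common square integrable majorant. They are therefore relatively compact in $L_2$, and the functions $b$ are relatively compact by assumption.
\fin

By the lemma, $\Pi_t$ is a centered Gaussian vector in $E$. The lemma and the identity
\begin{equation}\label{shift}
S_tI^sg=I^sS_tg+S_tI^s(\Un_{[0,t]}g)
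\end{equation}
show that $S_t$ maps $E$ into itself, and it is bounded by the closed graph theorem. For $h\in E$, the process $\Pi^h_t=\Pi_t+S_th$ is Markov by (\ref{ext}), and
$$Q_tf(h)=\esp\big[w_t(R+h)\,f(\Pi_t^h)\big]$$
defines a sub-Markovian semigroup. For $t>0$ the kernel $Q_t(h,\cdot)$ is carried by $E_0$. Indeed, $\Pi_t^h(0)=R_t+h(t)$ has a density, it lies in $\overline\OO$ when the weight is positive, and $\partial\OO$ is Lebesgue-null. For every continuous $h$ we write
$$p_T(h)=\esp\,w_T(R+h),\qquad p_T=p_T(0).$$

\section{Two-sided bounds for RLP}

We first determine $p_T$ up to a bounded factor.

\begin{theorem}\label{tA}
There exist $\kappa\in(0,\infty)$ and $C$ such that $1\le e^{\kappa T}p_T\le C$ for all $T\ge0$.
\end{theorem}

The first inequality comes from the argument of \cite{LS}, which we recall in the next paragraph. The rest of the section proves the second.

\subsection{Submultiplicativity}

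By (A) and (\ref{ext}), for every continuous $h$ and $0\le t\le T$,
\begin{equation}\label{and}
p_T(h)\le p_T,\qquad \esp\big[w_{T-t}(S_t(R+h))\,\big|\,\FF_t\big]\le p_{T-t}.
\end{equation}
In particular $p_{T+T'}\le p_Tp_{T'}$. Hence $-T^{-1}\log p_T$ converges to its supremum $\kappa$, and $p_T\ge e^{-\kappa T}$. We have $\kappa>0$ because $p_1<1$.

It is proved in \cite{LS}, Section 4, that a real Gaussian RLP satisfies
$$\liminf_{\ee\downarrow0}\ee^{1/H}\log\pb\Big[\sup_{[0,1]}|R|\le\ee\Big]>-\infty.$$
Since $V$ is bounded on a small cube, self-similarity gives $\kappa<\infty$.

We need a version of (\ref{and}) in which one window of time is left free.

\begin{lemma}\label{window}
Let $h$ be continuous, $0\le t_1\le t_2\le T$, and let $\xi\ge0$ be a function of the increments of $W$ on $[t_1,t_2]$. Then
$$\esp\Big[w_T(R+h)\;\xi\;\exp\Big(c_0\int_{t_1}^{t_2}|R+h|\Big)\Big]\le e^{C_0(t_2-t_1)}\,p_{t_1}\,p_{T-t_2}\;\esp\xi .$$
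\end{lemma}

\pf The integrand is at most $e^{C_0(t_2-t_1)}\,w_{t_1}(R+h)\,\xi\,w_{T-t_2}(S_{t_2}(R+h))$. Condition on $\FF_{t_2}$, then use (\ref{and}) and the independence of $\xi$ from $\FF_{t_1}$.
\fin

\subsection{Tightness of the extrapolations}

\begin{prop}\label{tight}
Let $A>0$, and let ${\cal T}$ be a set of times $T\ge2$ such that
\begin{equation}\label{hyp}
p_{T-r}\le e^{Ar}p_T\qquad\mbox{for all }r\in[1,T].
\end{equation}
For every $h\in E$, the measures $Q_T(h,\cdot)/p_T$, $T\in{\cal T}$, are tight on $E_0$.
\end{prop}

\pf The measure ${\bf P}=w_T(R+h)\,\pb/p_T$ has mass at most one. All bounds below refer to ${\bf P}$ and are uniform in $T\in{\cal T}$. Let $\omega_j$ be the oscillation of $W$ on $[T-j-1,T-j]\cap\R_+$, taken to be zero if this set is empty. For an integer $r\ge1$ put
$$\Sigma_r=c_0\int_{(T-r)_+}^T|R+h|+\sum_{0\le j<r}\omega_j .$$
Lemma \ref{window} and (\ref{hyp}) give ${\bf E}\,e^{\Sigma_r}\le e^{Cr}$. As $\Sigma_r\le Cr+e^{\Sigma_r-Cr}$, we get ${\bf E}\,\Sigma_r\le Cr+1$. Summing over dyadic $r$, we obtain for every $\gamma>1$
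\begin{equation}\label{weights}
{\bf E}\Big[\int_0^T\frac{|R_t+h(t)|}{(1+T-t)^\gamma}\,dt+\sum_{j\ge0}\frac{\omega_j}{(1+j)^\gamma}\Big]\le C_\gamma .
\end{equation}

Write $h=b+I^sg$ and $y=I^s(\Un_{[0,T]}(dW+g))(T+\cdot)\in{\cal Y}$. By (\ref{shift}),
$$\Pi^h_T=S_0y+I^sS_Tg .$$
The last term stays in a compact subset of $E$, since $S_Tg$ is continuous in $T$ and tends to $0$ in $L_2$. We check the conditions of Lemma \ref{compact} for $y$. It equals $(R+h-b)(T+\cdot)$ on $[-T,0]$ and vanishes before, so the integral in $N(y)$ has bounded expectation by (\ref{weights}).

Next split $y=y_1+y_2$, where $y_1$ is the contribution of $dW+g$ on $[T-2,T]$. By Lemma \ref{window} and (\ref{hyp}), the law of the increments of $W$ on this interval is at most $C$ times Wiener measure. The contribution of $g$ is bounded and equicontinuous on $[-1,2]$, and bounded in $C^k[1/2,2]$, by the Cauchy-Schwarz inequality. So $y_1$ is tight in $C[-1,2]$ and bounded in probability in $C^k[1/2,2]$.

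The function $y_2$ is smooth on $[-1,2]$. Integrating by parts on each unit interval gives
$$\sup_{[-1,2]}|y_2^{(k)}|\le C\sum_{j\ge2}(1+j)^{s-1-k}(\omega_j+\|g\|_2),$$
which has bounded expectation because $k+1-s>1$. Also $\int_{-1}^0|y_2|\le\int_{-1}^0(|y|+|y_1|)$ is bounded in probability. By Taylor's formula these two quantities control $\|y_2\|_{C^k[-1,2]}$. Lemma \ref{compact} now gives tightness in $E$.

Finally, conditioning on $\FF_{T-1}$ shows that $\Pi_T^h(0)=R_T+h(T)$ has a density bounded by $Cp_{T-1}/p_T\le C$. This variable is tight in $\R^n$ and takes values in $\overline\OO$, whose boundary is null. Hence it is tight in $\OO$.
\fin

\subsection{The cost of an extrapolation}

For $\delta\in\R$, introduce the weight with a margin
$$w_T^\delta(y)=\exp\Big(-\int_0^T\sup_{|z|\le1}V\big(y(t)+\delta z\Un_{\{t\le1\}}\big)\,dt\Big).$$
It is jointly log-concave in $(\delta,y)$, and $w_T^0=w_T$. Moreover $w^\delta_T(y)\le w_T(y+b)$ whenever $\|b\|_\infty\le|\delta|$.

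\begin{prop}\label{cost}
Every $h_0\in E_0$ has a decomposition $b_0+I^sg_0$ in which $b_0$ takes its values in $\OO$. There exist $\delta_0,c>0$, depending on $h_0$, such that
$$\esp\,w_T^\delta(R+h+I^sg)\ge c\,e^{-\|g\|_2^2}\,p_T$$
for all $T\ge0$, $g\in L_2$, $|\delta|<\delta_0$ and $\|h-h_0\|<\delta_0$.
\end{prop}

\pf In any decomposition of $h_0$, the function $b(t)-(1-t)_+h_0(0)$ vanishes at $0$ and on $[1,\infty)$. It is thus a uniform limit of elements of $C_c^\infty(0,1)\subset I^s(L_2)$. The first claim follows, since the segment $[0,h_0(0)]$ is a compact subset of $\OO$.

Choose $\delta_0$ such that $V\le C$ within distance $3\delta_0$ of the range of $b_0$. Write $h=b_1+I^sg_1$ with $\|b_1-b_0\|_\infty+\|g_1-g_0\|_2<\delta_0$. Then
$$w_T^\delta(y+b_1)\ge e^{-C}\varphi(y),\qquad \varphi(y)=\Un_{\{\sup_{[0,1]}|y|\le\delta_0\}}\,w_T(y).$$
By (D) and then (B),
$$\esp\,\varphi(R+I^s(g_1+g))\ge e^{-\|g_1\|_2^2-\|g\|_2^2}\;\pb\Big[\sup_{[0,1]}|R|\le\delta_0\Big]\,p_T,$$
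which proves the second claim.
\fin

\subsection{Proof of Theorem \ref{tA}}

We do not know (\ref{hyp}) for all times yet, so we first select times where it is automatic. Call an integer $T$ a {\em record} if it maximizes $e^{(\kappa+1)j}p_j$ over the integers $0\le j\le T$. Since $p_T$ is non-increasing, the records $T\ge2$ satisfy (\ref{hyp}) with $A=2(\kappa+1)$.

By Proposition \ref{tight} there is a compact set ${\cal C}\subset E_0$ such that $Q_T(0,{\cal C})\ge p_T/2$ for all these records. By Proposition \ref{cost} and compactness, $p_{T'}(h)\ge c\,p_{T'}$ for all $h\in{\cal C}$ and $T'\ge0$. Therefore
$$p_{T+T'}=\int p_{T'}(h)\,Q_T(0,dh)\ge c\,p_T\,p_{T'} .$$
Iterating gives $p_{jT}\ge(c\,p_T)^j$, and letting $j\to\infty$ gives $c\,p_T\le e^{-\kappa T}$. So $e^{\kappa T}p_T\le C$ at every record.

If $T$ is any integer and $T'$ is the last record not exceeding $T$, then
$$e^{(\kappa+1)T}p_T\le e^{(\kappa+1)T'}p_{T'}\le Ce^{T'}\le Ce^T .$$
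Non-integer times follow by monotonicity.
\fin

\section{Existence of the limits for RLP}

Set $P_t=e^{\kappa t}Q_t$ and $u_T=P_T1$. By Theorem \ref{tA} and (\ref{and}), $u_T\le C$ on $E$. Moreover (\ref{hyp}) now holds for all $T\ge2$ with one constant $A$, so the measures $P_T(h,\cdot)$, $T\ge2$, are tight on $E_0$ for each $h$.

\begin{theorem}\label{tR}
There exist a bounded continuous function $u:E_0\to(0,\infty)$, with $P_tu=u$ for all $t$, and a probability measure $\pi$ on $E_0$ such that
$$\lim_{T\to\infty}P_Tf(h)=u(h)\,\pi(f)$$
for every $h\in E_0$ and every bounded continuous $f$ on $E_0$.
\end{theorem}

To express this in terms of paths, fix $\ell>0$ and two bounded Lipschitz functions $F,G$ on $C[0,\ell]$. For $T\ge2\ell$ put
$$\Psi_T(y)=F(y)\,G(S_{T-\ell}\,y),\qquad \Lambda_T(h)=e^{\kappa T}\,\esp\,(w_T\Psi_T)(R+h).$$
Define finite measures on $C[0,\ell]$ by
$$\mu_h(F)=e^{\kappa\ell}\,\esp\big[(w_\ell F)(R+h)\,u(\Pi^h_\ell)\big],\qquad
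\nu(G)=e^{\kappa\ell}\int\esp\,(w_\ell G)(R+h)\;\pi(dh).$$

\begin{corollary}\label{cR}
The functions $\Lambda_T$ are uniformly bounded and equicontinuous on $E_0$, and $\Lambda_T(h)\to\mu_h(F)\,\nu(G)$. Moreover $\mu_h(1)=u(h)$ and $\nu(1)=1$. In particular, for every $x\in\OO$,
$$\esp\,w_T(x+R)\sim u(x)\,e^{-\kappa T}.$$
\end{corollary}

\subsection{Dependence on the shift}

\begin{lemma}\label{feller}
Let $h\in E_0$ and $t>0$. Almost surely, $w_t$ is continuous on $C[0,t]$ at the point $R+h$. The operator $P_t$ preserves the bounded continuous functions on $E_0$.
\end{lemma}

\pf Let $\rho$ be the gauge of $\OO$ and $\xi=\sup_{[0,t]}\rho(R+h)$. By (C), the function $r\mapsto\pb[\xi\le r]$ is log-concave. It is positive for $r>\rho(h(0))$, because the support of $R$ contains every continuous path starting at $0$. It is thus continuous at $r=1$, and $\xi\ne1$ a.s.

If $\xi>1$, then $w_t$ vanishes near $R+h$. If $\xi<1$, the path stays in a compact subset of $\OO$, so $w_t$ is continuous at $R+h$ and $\Pi_t^h\in E_0$. The second claim follows by dominated convergence.
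\fin

Suppose that $h=h_0+b+I^sg$, and put
$$\rho_0=w_T(R+h_0),\qquad\rho_1=\EE_T(g)\,w_T(R+h_0+b).$$
By (D) and (\ref{shift}), for bounded $\Psi$ on $C[0,T]$ and bounded $f$ on $E$,
\begin{align}
\esp\,(w_T\Psi)(R+h)&=\esp\big[\rho_1\,\Psi(R+h_0+b)\big],\label{cm1}\\
Q_Tf(h)&=\esp\big[\rho_1\,f(\Pi_T^{h_0}+I^sS_Tg)\big]\qquad(T\ge1).\label{cm2}
\end{align}

\begin{prop}\label{equi}
Let $h_0\in E_0$. If $\delta=\|b\|_\infty+\|g\|_2$ is small enough, then $e^{\kappa T}\esp|\rho_1-\rho_0|\le C\sqrt\delta$ for all $T$. Consequently the families $(u_T)$, $(\Lambda_T)$ and, for $f$ bounded and Lipschitz, $(P_Tf)_{T\ge1}$ are equicontinuous at $h_0$.
\end{prop}

\pf By (C), the function $v_T(\delta,h)=e^{\kappa T}\esp\,w_T^\delta(R+h)$ is log-concave on $\R\times E$. By Theorem \ref{tA} and Proposition \ref{cost}, it lies between two positive constants on a fixed ball around $(0,h_0)$. A convex function bounded on a ball is Lipschitz on the ball of half the radius. So $v_T$ is Lipschitz near $(0,h_0)$, uniformly in $T$.

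Now $\sqrt{\rho_0\rho_1}\ge e^{-\delta^2/8}\,\EE_T(g/2)\,w_T^\delta(R+h_0)$. By (D),
$$e^{\kappa T}\,\esp(\sqrt{\rho_1}-\sqrt{\rho_0})^2\le v_T(0,h_0)+v_T(0,h)-2e^{-\delta^2/8}\,v_T(\delta,h_0+I^sg/2)\le C\delta .$$
The Cauchy-Schwarz inequality gives the first claim. The second follows from (\ref{cm1}) and (\ref{cm2}), since $\|b\|_\infty\le\delta$ and $\|I^sS_Tg\|\le\delta$.
\fin

\subsection{Proof of Theorem \ref{tR} and Corollary \ref{cR}}

The means $T^{-1}\int_0^Tu_t\,dt$ are uniformly bounded, equicontinuous, and locally bounded away from zero on $E_0$. Along a subsequence they converge pointwise to a bounded, continuous, positive function $u$. By dominated convergence $P_tu=u$ for every $t$. Thus
$$\hat P_t\varphi=u^{-1}P_t(u\varphi)$$
is a Markov semigroup on $E_0$. It preserves bounded continuous functions, and $(\hat P_t(h,\cdot))_{t\ge2}$ is tight for each $h$. By the Krylov-Bogolyubov theorem, $\hat P_1$ has an invariant probability $\hat\pi$.

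Let $U\subset E_0$ be an open ball centered at $0$. We claim that for every $h\in E_0$,
\begin{equation}\label{access}
\hat P_t(h,U)>0\qquad\mbox{for all large }t.
\end{equation}
Write $h=b+I^sg$ with $b$ valued in $\OO$, and apply (\ref{cm2}) with $h_0=0$. For large $t$ we have $I^sS_tg\in U$. The integrand is then positive whenever $(R,\Pi_t)$ is close to $0$ in $C[0,t]\times E$. A centered Gaussian vector charges every neighbourhood of $0$, which proves (\ref{access}).

Run two independent chains with kernel $\hat P_1$ from $h,h'\in E_0$, and let $\sigma$ be the first time when both are in $U$. Given $\ee>0$, tightness provides a compact set ${\cal C}\subset E_0^2$ which contains the pair with probability at least $1-\ee$ at each time $j\ge2$. So the pair visits ${\cal C}$ infinitely often with probability at least $1-\ee$. The functions $\hat P_j(\cdot,U)$ are lower semi-continuous. By (\ref{access}) and compactness, there are $j_0$ and $c>0$ such that, from any point of ${\cal C}$, the pair enters $U^2$ within $j_0$ steps with probability at least $c$. By the strong Markov property $\pb[\sigma<\infty]\ge1-\ee$. Hence $\sigma<\infty$ a.s.

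Let ${\cal L}$ be the class of bounded Lipschitz $f$ on $E$ such that $f/u$ is bounded on $E_0$. It contains all Lipschitz functions supported in a small enough ball around any point of $E_0$, so it determines locally finite measures on $E_0$. For $f\in{\cal L}$ and $\varphi=f/u$, the Markov property at $\sigma$ gives
$$\limsup_{T\to\infty}|\hat P_T\varphi(h)-\hat P_T\varphi(h')|\le\sup_{t\ge1}\ \mathop{\rm osc}_{U}\,(P_tf/u).$$
By Proposition \ref{equi} the right-hand side tends to $0$ as $U$ shrinks, so the left-hand side is zero.

It follows that $\hat\pi$ is the only invariant probability of $\hat P_1$. As $\hat\pi\hat P_t$ is also invariant, $\hat\pi\hat P_t=\hat\pi$ for every $t$. Integrating in $h'$ with respect to $\hat\pi$, we obtain
$$P_Tf(h)\to u(h)\,\pi(f)\qquad(f\in{\cal L}),\qquad\mbox{where }\pi=u^{-1}\hat\pi .$$
The measures $P_T(h,\cdot)$ are bounded and tight, so they converge weakly to $u(h)\pi$. In particular $u_T\to\pi(1)u$, and the definition of $u$ forces $\pi(1)=1$. This proves the theorem.

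For the corollary, put $G^*(h)=e^{\kappa\ell}\esp\,(w_\ell G)(R+h)$. This function is bounded, and continuous on $E_0$ by Lemma \ref{feller}. By the Markov property,
$$\Lambda_T(h)=e^{\kappa\ell}\,\esp\big[(w_\ell F)(R+h)\;P_{T-2\ell}\,G^*(\Pi^h_\ell)\big].$$
The convergence follows from the theorem by dominated convergence. We have $\mu_h(1)=P_\ell u(h)=u(h)$, and the choice $F=G=1$ gives $\nu(1)=1$.
\fin

\section{The contribution of LMP: existence of the limits for fractional Brownian motion}

In this section $0<H<1$, $d=H-1/2$ and $\theta=nd^2/2$. We keep the notations $\kappa,\Psi_T,\nu$ of Section 4. Here is our main result.

\begin{theorem}\label{tB}
For every $x\in\OO$ and $\ell>0$ there is a finite non-zero measure $\tilde\mu_x$ on $C[0,\ell]$ such that, for all bounded Lipschitz $F$ and $G$,
$$\lim_{T\to\infty}T^\theta e^{\kappa T}\,\esp\,(w_T\Psi_T)(x+B)=\tilde\mu_x(F)\,\nu(G).$$
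\end{theorem}

\begin{remarks}{\em
(a) The choice $F=G=1$ gives (\ref{main}) with $c(x)=\tilde\mu_x(1)\in(0,\infty)$.

\medskip\noindent
(b) Under the probability proportional to $w_T(x+B)\,\pb$, the first and last pieces of length $\ell$ of the path converge jointly in law to $(\tilde\mu_x/c(x))\otimes\nu$. The first factors are consistent in $\ell$ and define the process confined forever. The second factor is the Yaglom limit at the level of paths. It does not depend on $x$, and it is the same for $B$ and $R$.}
\end{remarks}

When $d=0$ we have $M=0$ and the theorem is Corollary \ref{cR}. From now on $d\neq0$ and $x$ is fixed.

\subsection{The energy of the long memory}

For $t,y>0$,
$$\int_0^t\Big(\frac{t-v}v\Big)^d\frac{dv}{v+y}=\frac\pi{\sin\pi d}\Big(\Big(1+\frac ty\Big)^d-1\Big).$$
This follows for $y>t$ by expanding in powers of $t/y$, and in general by analyticity. By the stochastic Fubini theorem, $M=I^sm$, where
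$$m(t)=\frac{\sin\pi d}\pi\int_0^\infty\frac{(y/t)^d}{t+y}\,d\tilde W_y .$$
Kernels of this kind are classical in prediction theory \cite{GN} \cite{Pi}. The process $m$ is smooth on $(0,\infty)$ and self-similar of index $-1/2$. In particular $\esp|m(t)|^2=C/t$. Put
$$\Delta(r)=\esp\exp\Big(-\frac12\int_1^r|m|^2\Big),\qquad r\ge1 .$$

\begin{lemma}\label{kac}
There is $c_1\in(0,\infty)$ such that $\Delta(r)\sim c_1r^{-\theta}$ as $r\to\infty$.
\end{lemma}

\pf Each coordinate of $\zeta(a)=e^{a/2}m(e^a)$ is a stationary moving average with kernel $\sin(\pi d)\,e^{-da}/(2\pi\cosh(a/2))$. Hence its covariance function $\gamma$ has Fourier transform
$$\hat\gamma(\omega)=\Big|\frac{\sin\pi d}{\cos\pi(d-i\omega)}\Big|^2=\frac{\sin^2\pi d}{\cosh^2\pi\omega-\sin^2\pi d}.$$
As $\int_1^r|m|^2=\int_0^{\log r}|\zeta|^2$, we have $\Delta(r)=\det(1+\Gamma_{\log r})^{-n/2}$, where $\Gamma_a$ is the convolution by $\gamma$ on $L_2[0,a]$.

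The Kac-Akhiezer formula (\cite{Ka} \cite{Ak}; see also \cite{BS}, Chapter 10) states that, if $\hat\gamma\ge0$ is a Schwartz function, then
$$\log\det(1+\Gamma_a)-\frac a{2\pi}\int_\R\log(1+\hat\gamma(\omega))\,d\omega$$
has a finite limit as $a\to\infty$. Here the integral vanishes at $d=0$, and its derivative in $d$ is
$$\int_\R\frac{2\pi\sin2\pi d}{\cosh2\pi\omega+\cos2\pi d}\,d\omega=4\pi d .$$
So the integral equals $2\pi d^2$, and the lemma follows.
\fin

For $L\ge1$ set $h_L=x+I^s(\Un_{[0,L]}m)$. The contribution of $[0,1/4]$ belongs to $E$ by Lemma \ref{compact}, and $m$ is square integrable on $[1/4,L]$. So $h_L\in E_0$ and $h_L(0)=x$. For $T\ge L$, define
$$d\pb_{L,T}=\frac1{\Delta(T/L)}\exp\Big(-\frac12\int_L^T|m|^2\Big)\,d\pb,\qquad J_{L,T}=\int_L^Tm\cdot dW .$$
By self-similarity $\pb_{L,T}$ is a probability. Under it, $W$ is still a Brownian motion independent of $\tilde W$. By (B), closed symmetric convex conditions on $m$ or $h_L-x$ are at least as likely under $\pb_{L,T}$ as under $\pb$.

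Applying (D) conditionally on $\tilde W$, we get for every event $A\in\sigma(\tilde W)$ and every bounded $\Psi$ on $C[0,T]$
\begin{equation}\label{tilt}
\esp\big[\Un_A\,(w_T\Psi)(x+B)\big]=\Delta(T/L)\;\esp_{L,T}\big[\Un_A\,e^{J_{L,T}}\,(w_T\Psi)(R+h_L)\big].
\end{equation}

\subsection{The cross term}

Without the weight, $J_{L,T}$ has variance of order $\log(T/L)$. We show that confinement makes it small, uniformly in $T$. Put $\eta=\frac13\min(H,1/2)$ and
$$Z_L=\max_{0\le i\le3}\ \sup_{t\ge L}\ t^{i+1/2-\eta}\,|m^{(i)}(t)|,\qquad\Omega_L=\{Z_L\le1\}.$$
The events $\Omega_L$ increase with $L$. Summing over dyadic intervals shows that $\esp Z_1<\infty$, and $Z_L$ has the law of $L^{-\eta}Z_1$. By (B) and Fernique's theorem, for all $1\le L'\le T$,
\begin{equation}\label{bad}
\pb_{L',T}[\Omega_L^c]\le\pb[\Omega_L^c]\le C\exp(-cL^{2\eta}).
\end{equation}

\begin{prop}\label{cross}
There are $c,C$ such that, for $L\ge2$ and $T\ge2L$, on the event $\Omega_L$,
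$$e^{\kappa T}\,\esp\big[w_T(R+h_L)\exp(cL^\eta|J_{L,T}|)\,\big|\,\tilde W\big]\le C .$$
\end{prop}

\pf Fix $\tilde W$ in $\Omega_L$ and write $X=R+h_L$. Let $\psi$ be a smooth cut-off with values in $[0,1]$, supported in $[L,T]$, equal to $1$ on $[L+1,T-1]$, with derivatives bounded independently of $L,T$. Then $J_{L,T}=J_0+J_1+J_2$, where $J_0=\int\psi m\cdot dW$ and $J_1,J_2$ are Wiener integrals over $[L,L+1]$ and $[T-1,T]$. By convexity of the exponential we may treat the three terms separately.

The variances of $J_1,J_2$ are at most $L^{2\eta-1}\le L^{-2\eta}$. For these terms the bound follows from Lemma \ref{window} and Theorem \ref{tA}.

Since $D^s(X-x)=dW+\Un_{[0,L]}m$, the term $J_0$ is a linear functional of the confined path:
$$J_0=\int_0^Tf(t)\cdot(X_t-x)\,dt,\qquad f=D^s_-(\psi m).$$
Here $D_-^s$ is the adjoint of $D^s$. For $0<s<2$ it is given by Marchaud's formula (\cite{SKM}, Section 5)
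$$D_-^s\varphi(t)=c_s\int_0^\infty\frac{\varphi(t)-2\varphi(t+r)+\varphi(t+2r)}{r^{1+s}}\,dr .$$
The $L_1$-norm in $t$ of the numerator is at most $\min(4\|\varphi\|_1,\,2r\|\varphi'\|_1,\,r^2\|\varphi''\|_1)$. Put $\beta=1/2+2\eta$, so that $\beta<\min(s,1)$. Splitting the integral at $r=1$ gives
\begin{equation}\label{march}
\|D_-^s\varphi\|_1\le C\big(\|\varphi''\|_1+\|\varphi\|_1^{1-\beta}\|\varphi'\|_1^\beta\big).
\end{equation}

With a smooth dyadic partition of unity write $\psi m=\sum\varphi_N$, where $N\ge L/2$ runs over the powers of $2$ and $\varphi_N$ is supported in $[N/2,2N]$. The derivatives of $\psi$ live on two unit intervals, so on $\Omega_L$
$$\|\varphi_N\|_1\le CN^{1/2+\eta},\qquad\|\varphi_N^{(i)}\|_1\le CN^{-1/2+\eta}\quad(i=1,2,3).$$
Applied to $\varphi_N$ and to $\varphi_N'$, (\ref{march}) gives the bound $CN^{-\eta}$. Hence the numbers $a_j=\sup_{[j,j+1]}|f|$ satisfy
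$$a:=\sum_{0\le j<T}a_j\le\|f\|_1+\|f'\|_1\le CL^{-\eta}.$$
By Jensen's inequality,
$$\exp(c_0|J_0|/a)\le e^{c_0|x|}\sum_{0\le j<T}\frac{a_j}a\,\exp\Big(c_0\int_j^{(j+1)\wedge T}|X|\Big).$$
We conclude by applying Lemma \ref{window} and Theorem \ref{tA} to each term.
\fin

\subsection{Proof of Theorem \ref{tB}}

Let $L$ be large and $T\ge2L$. We compare the two finite measures on $C[0,T]$
$${\bf Q}_T(\Psi)=e^{\kappa T}\,\esp\,(w_T\Psi)(x+B),\qquad
{\bf Q}_{L,T}(\Psi)=\Delta(T/L)\,e^{\kappa T}\,\esp_{L,T}\,(w_T\Psi)(R+h_L).$$

We first bound the mass of ${\bf Q}_{L,T}$ from below. Choose a symmetric convex compact set ${\cal C}\subset\{h\in E:h(0)=0\}$ and a constant $C$ such that the event
$$\Big\{h_1-x\in{\cal C},\ \int_1^L|m|^2\le C\log L\Big\}$$
has $\pb$-probability at least $1/2$. By (B) the same is true under $\pb_{L,T}$. On this event, Proposition \ref{cost} with $g=\Un_{(1,L]}m$ and the compactness of $x+{\cal C}\subset E_0$ give $u_T(h_L)\ge cL^{-C}$. Therefore
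\begin{equation}\label{mass}
{\bf Q}_{L,T}(1)\ge c\,L^{-C}\Delta(T/L).
\end{equation}

By (\ref{tilt}) with $A=\Omega_L$, the total variation $\|{\bf Q}_T-{\bf Q}_{L,T}\|$ is at most $e_1+e_2+e_3$, where
\begin{align*}
e_1&=\Delta(T/L)\,e^{\kappa T}\,\esp_{L,T}\big[\Un_{\Omega_L}\,|e^{J_{L,T}}-1|\,w_T(R+h_L)\big],\\
e_2&=\Delta(T/L)\,\esp_{L,T}\big[\Un_{\Omega_L^c}\,u_T(h_L)\big],\\
e_3&=e^{\kappa T}\,\esp\big[\Un_{\Omega_L^c}\,w_T(x+B)\big].
\end{align*}
Splitting according to whether $|J_{L,T}|\le L^{-\eta/2}$, and using Proposition \ref{cross} in the other case, we get
$$e_1\le2L^{-\eta/2}\,{\bf Q}_{L,T}(1)+C\Delta(T/L)\exp(-cL^{\eta/2}).$$
Since $u_T\le C$, (\ref{bad}) gives $e_2\le C\Delta(T/L)\exp(-cL^{2\eta})$.

For $e_3$, put $L_j=2^jL$ and let $j_*$ be the largest $j\ge0$ with $2L_j\le T$. The event $\Omega_L^c$ is the union of $\Omega_{L_{j_*}}^c$ and of the sets $\Omega_{L_j}\setminus\Omega_{L_{j-1}}$, $1\le j\le j_*$. On the $j$-th set we apply (\ref{tilt}) and Proposition \ref{cross} with $L_j$ in place of $L$. By (\ref{bad}) its contribution is at most
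$$C\Delta(T/L_j)\exp(-cL_j^{2\eta}).$$
By (\ref{and}) and Theorem \ref{tA}, the contribution of $\Omega_{L_{j_*}}^c$ is at most $C\pb[\Omega^c_{L_{j_*}}]$. This obeys the same bound with $j=j_*$, because $T/L_{j_*}<4$. By Lemma \ref{kac}, $\Delta(T/L_j)\le C2^{j\theta}\Delta(T/L)$. Summing over $j$ gives $e_3\le C\Delta(T/L)\exp(-cL^{2\eta})$.

In view of (\ref{mass}), we have proved that for large $L$ and all $T\ge2L$,
\begin{equation}\label{tv}
\|{\bf Q}_T-{\bf Q}_{L,T}\|\le CL^{-\eta/2}\,{\bf Q}_{L,T}(1).
\end{equation}

Now fix $L$ and let $T\to\infty$. Under $\pb_{L,T}$, $h_L-x$ is a centered Gaussian vector in $\{h\in E:h(0)=0\}$. These laws are tight by (B). The variance of each linear functional decreases with $T$, since the quadratic form in the density increases. Hence the law of $h_L$ converges weakly to a probability $\lambda_L$ on $E_0$. We have ${\bf Q}_{L,T}(\Psi_T)=\Delta(T/L)\,\esp_{L,T}\Lambda_T(h_L)$, and by Corollary \ref{cR} the functions $\Lambda_T$ converge boundedly and uniformly on compact subsets of $E_0$. With Lemma \ref{kac}, this yields
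\begin{equation}\label{limL}
T^\theta\,{\bf Q}_{L,T}(\Psi_T)\to\mu^L(F)\,\nu(G),\qquad\mu^L=c_1L^\theta\int\mu_h\,\lambda_L(dh).
\end{equation}
The measure $\mu^L$ is finite and non-zero.

Take $F=G=1$. By (\ref{tv}) and (\ref{limL}), the lower and upper limits of $T^\theta{\bf Q}_T(1)$ lie between $(1-CL^{-\eta/2})\mu^L(1)$ and $(1+CL^{-\eta/2})\mu^L(1)$ for every large $L$. They are therefore equal to some $c(x)\in(0,\infty)$, and $\mu^L(1)\to c(x)$.

Next take $G=1$ and $|F|\le1$. The same two relations give $\|\mu^L-\mu^{L'}\|\le CL^{-\eta/2}$ for $L'\ge L$. So $\mu^L$ converges in total variation to a measure $\tilde\mu_x$ of mass $c(x)$. For general $F,G$, letting $T\to\infty$ and then $L\to\infty$ in (\ref{tv}) and (\ref{limL}) completes the proof.
\fin

\section{Examples: particular potentials}

In this section $X$ is either $R$, with $H>0$ and $\theta=0$, or $B$, with $0<H<1$ and $\theta=n(2H-1)^2/8$. Let $K\subset\R^n$ be a symmetric convex body with gauge $|\cdot|_K$, and let $\|X\|_p$ be the norm of $t\mapsto|X_t|_K$ in $L_p[0,1]$.

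\subsection{Exit times and the supremum norm}

Take $V=0$ on $K$ and $V=+\infty$ outside. Let $x$ be interior to $K$ and let $\tau$ be the exit time of $x+X$. Then $w_T(x+X)=\Un_{\{\tau>T\}}$ a.s., and Corollary \ref{cR} and Theorem \ref{tB} give the following.

\begin{corollary}\label{exit}
There is $c(x)\in(0,\infty)$ such that $\pb[\tau>T]\sim c(x)T^{-\theta}e^{-\kappa T}$. Given $\{\tau>T\}$, the process $x+X$ converges in law in $C(\R_+)$, and $x+X_T$ converges in law to a limit which does not depend on $x$. By self-similarity,
$$\pb\big[\|X\|_\infty\le\ee\big]\sim c(0)\,\ee^{\theta/H}\exp\big(-\kappa\,\ee^{-1/H}\big),\qquad\ee\downarrow0 .$$
\end{corollary}

For $H=1/2$ this is classical. For $X=R$ and $H=3/2$, the pair formed by $R$ and its derivative is a Langevin diffusion, whose quasi-stationary behaviour in smooth domains was obtained in \cite{LRR}. We know of no earlier result of this precision when $H+1/2$ is not an integer.

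\subsection{$L_p$-norms}

As in \cite{LS}, we pass through the Laplace transform. De Bruijn's theorem only recovers logarithms, so we use a local limit theorem instead. Tauberian arguments of this type can be found in \cite{BKS}.

\begin{corollary}\label{lp}
Let $1\le p<\infty$, $q=1+pH$, and let $\kappa$ be the constant of the potential $V=|\cdot|_K^p$. There is $c\in(0,\infty)$ such that, as $\ee\downarrow0$,
$$\pb\big[\|X\|_p\le\ee\big]\sim c\,\ee^{(2\theta+1)/(2H)}\exp\big(-{\cal K}\,\ee^{-1/H}\big),\qquad{\cal K}=(q-1)(\kappa/q)^{q/(q-1)}.$$
\end{corollary}

\pf Put $\Phi(r)=\pb[\|X\|_p^p\le r]$ and $z(T)=\esp\exp(-T^q\|X\|_p^p)$. By self-similarity $z(T)=\esp\,w_T(X)\sim cT^{-\theta}e^{-\kappa T}$. Let $Y_T$ be a random variable with density
$$y\mapsto e^{-y}\,\Phi(yT^{-q})/z(T),\qquad y>0 .$$
This density is log-concave by (C). For $a>-1$,
$$\esp\,e^{-aY_T}=\frac{z((1+a)^{1/q}\,T)}{(1+a)\,z(T)} .$$
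Taking $a=t/\sqrt T$ with $t\in\R$, we see that $(Y_T-\kappa T/q)/\sqrt T$ converges in law to a centered Gaussian variable of variance $\kappa(q-1)/q^2$.

Log-concave densities which converge in law to a continuous density converge uniformly (\cite{CS}, Proposition 2). Evaluating the density of $Y_T$ at $y=\kappa T/q$ thus gives
$$\Phi\big((\kappa/q)\,T^{-pH}\big)\sim c\,T^{-\theta-1/2}\exp\big(-\kappa(1-1/q)T\big).$$
It remains to set $\ee^p=(\kappa/q)T^{-pH}$.
\fin

For $n=1$, the power of $\ee$ in front of the exponential is given by the following table.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
Process & Supremum & $L_p$, $1\le p<\infty$\\
\hline\hline
$R$ & $0$ & $1/(2H)$\\
\hline
$B$ & $(H-1/2)^2/(2H)$ & $\big(1+(H-1/2)^2\big)/(2H)$\\
\hline
\end{tabular}
\end{center}

For $H=1/2$ we recover the Brownian powers $0$ and $1$, see \cite{BM}. For $X=B$ and $p=2$ the result is that of \cite{CK}, obtained there by spectral methods. We refer to \cite{NP} for the Hilbertian theory, which also covers integrated Brownian motions. For fractional Brownian motion with $H\neq1/2$, all cases $p\ne2$ appear to be new.

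\section{Concluding remarks}

(a) The exponent $\theta$ is explicit, but the constants $\kappa$ and $c(x)$ are not. The proof of Theorem \ref{tR}, which relies on compactness, gives no rate of convergence.

\medskip\noindent
(b) Talagrand's integral test for the lower classes of fractional Brownian motion \cite{Ta} is stated in terms of the function $\pb[\|B\|_\infty\le\ee]$, and the logarithmic asymptotics do not decide its critical cases. With Corollary \ref{exit}, the constant $\kappa$ is the only unknown left in this test.

\medskip\noindent
(c) Symmetry and convexity of $V$ enter through (A), (B) and (C). Since $\theta$ comes from the long memory process alone, we expect the same exponent for every smooth bounded domain, but we have not proved this.

\medskip\noindent
(d) The inequalities (\ref{and}) remain valid for the symmetric stable processes of \cite{LS} with locally bounded paths. Our reverse inequality uses the Cameron-Martin formula, and the confinement problem for non-Gaussian fractional processes remains open.

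\begin{thebibliography}{99}\small

\bibitem{Ak} N.~I. Akhiezer. The continual analogues of some theorems on Toeplitz matrices. {\em Ukrain. Mat. Zh.} 16 (1964).

\bibitem{BKS} A.~A. Balkema, C. Kl\"uppelberg and U. Stadtm\"uller. Tauberian results for densities with Gaussian tails. {\em J. London Math. Soc.} 51 (1995).

\bibitem{Bo} V.~I. Bogachev. {\em Gaussian Measures.} Amer. Math. Soc., 1998.

\bibitem{BM} A.~A. Borovkov and A.~A. Mogulskii. On probabilities of small deviations for stochastic processes. {\em Siberian Adv. Math.} 1 (1991).

\bibitem{BS} A. B\"ottcher and B. Silbermann. {\em Analysis of Toeplitz Operators.} 2nd ed., Springer, 2006.

\bibitem{CLRS} X. Chen, W.~V. Li, J. Rosi\'nski and Q.-M. Shao. Large deviations for local times and intersection local times of fractional Brownian motions and Riemann-Liouville processes. {\em Ann. Probab.} 39 (2011).

\bibitem{CK} P. Chigansky and M. Kleptsyna. Exact asymptotics in eigenproblems for fractional Brownian covariance operators. {\em Stochastic Process. Appl.} 128 (2018).

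\bibitem{CMS} P. Collet, S. Mart\'{\i}nez and J. San Mart\'{\i}n. {\em Quasi-Stationary Distributions.} Springer, 2013.

\bibitem{CS} M. Cule and R. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. {\em Electron. J. Stat.} 4 (2010).

\bibitem{GN} G. Gripenberg and I. Norros. On the prediction of fractional Brownian motion. {\em J. Appl. Probab.} 33 (1996).

\bibitem{Ha} M. Hairer. Ergodicity of stochastic differential equations driven by fractional Brownian motion. {\em Ann. Probab.} 33 (2005).

\bibitem{Ka} M. Kac. Toeplitz matrices, translation kernels and a related problem in probability theory. {\em Duke Math. J.} 21 (1954).

\bibitem{LaS} A. Lasota and T. Szarek. Lower bound technique in the theory of a stochastic differential equation. {\em J. Differential Equations} 231 (2006).

\bibitem{LRR} T. Leli\`evre, M. Ramil and J. Reygner. Quasi-stationary distribution for the Langevin process in cylindrical domains, Part I. {\em Stochastic Process. Appl.} 144 (2022).

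\bibitem{LL} W.~V. Li and W. Linde. Existence of small ball constants for fractional Brownian motions. {\em C. R. Acad. Sci. Paris} 326 (1998).

\bibitem{LS} M. Lifshits and T. Simon. Small deviations for fractional stable processes. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).

\bibitem{NP} A. Nazarov and Yu. Petrova. $L_2$-small ball asymptotics for Gaussian random functions: a survey. {\em Probab. Surveys} 20 (2023).

\bibitem{Pi} J. Picard. Representation formulae for the fractional Brownian motion. {\em S\'eminaire de Probabilit\'es XLIII}, Springer, 2011.

\bibitem{Ro} T. Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. {\em Far East J. Theor. Stat.} 48 (2014).

\bibitem{Ru} D. Ruelle. Statistical mechanics of a one-dimensional lattice gas. {\em Comm. Math. Phys.} 9 (1968).

\bibitem{SKM} S.~G. Samko, A.~A. Kilbas and O.~I. Marichev. {\em Fractional Integrals and Derivatives.} Gordon and Breach, 1993.

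\bibitem{Sh} Q.-M. Shao. A Gaussian correlation inequality and its applications to the existence of small ball constant. {\em Stochastic Process. Appl.} 107 (2003).

\bibitem{Ta} M. Talagrand. Lower classes for fractional Brownian motion. {\em J. Theoret. Probab.} 9 (1996).

\bibitem{TWY} M. Tong, R. Wang and Q. Yang. Small ball probabilities and Chung's law of the iterated logarithm for Gaussian Volterra processes with power-type kernels. arXiv:2608.05679.

\bibitem{VZ} F. Viens and J. Zhang. A martingale approach for fractional Brownian motions and related path dependent PDEs. {\em Ann. Appl. Probab.} 29 (2019).

\bibitem{Zh} L.-X. Zhang. Chung-type laws of the iterated logarithm for $m$-fold weighted integrated fractional processes. arXiv:2604.01701.

\end{thebibliography}

\end{document}
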